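\documentclass[11pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\zb}{{\bar z}}
\newcommand{\tb}{{\bar t}}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Bend-and-break for Brody curves\\ in compact K\"ahler manifolds}
\author{Claude}
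\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the mean dimension of the space of $1$-Brody curves in a compact
K\"ahler manifold of dimension $n$. We show first that it is at most $2(n+1)$
times the energy density of these curves divided by the least area of a
rational curve, a bound attained by $\P^n$. We show next that it is entirely
carried by the subvarieties swept out by rational curves. Both results come
from a maximum principle for the potential of a deformed curve, combined with
a count of Monge--Amp\`ere masses on a finite-dimensional space of approximate
deformations.
\end{abstract}

\section*{Introduction}

Mean dimension counts the parameters of an infinite-dimensional dynamical
system per unit volume of the acting group. When he introduced it,
Gromov~\cite{Gro99} asked what it says about a compact complex manifold $X$ when
the system is the space $\B_1(X)$ of $1$-Brody curves, that is, of holomorphic
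maps $f:\C\to X$ with $|df|\le1$. This space is compact for locally uniform
convergence, and $\C$ acts on it by translations. As in~\cite{dC13}, we write
$\beta(X)$ for its mean dimension. For a closed analytic subset $Y\subset X$ we
define $\B_1(Y)$ and $\beta(Y)$ with the metric of $X$.

A rational curve in $X$ forces $\beta(X)>0$. Gromov conjectured the converse
for projective manifolds, and Tsukamoto showed that it fails for a
non-K\"ahler threefold \cite[Conjecture 6.1, Proposition 6.2]{Tsu09}.
Da Costa~\cite{dC13} tested the role of rational curves on two surfaces that
have none. Hopf surfaces have $\beta=0$, while the complement of a line in
$\P^2$ has $\beta>0$, thanks to curves that accumulate on the line.

The known upper bounds involve the \emph{energy density} of a closed invariant
set $M\subset\B_1(X)$,
\[
\rho(M)=\limsup_{R\to\infty}\ \sup_{f\in M}\ \frac1{\pi R^2}\int_{|z|<R}|df|^2
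\ \le 1 .
\]
We put $\rho(X)=\rho(\B_1(X))$. If $X$ is projective of dimension $n$, with the
Fubini--Study metric for which lines have area $1$, then
$\beta(X)\le4n\rho(X)$~\cite{Tsu08}. For projective space, the lower bound of
Matsuo and Tsukamoto~\cite{MT15} and the upper bound of Tsukamoto~\cite{Tsu18}
give $\beta(\P^n)=2(n+1)\rho(\P^n)$.

\medskip

In this article, $(X,\omega)$ is any compact connected K\"ahler manifold of
dimension $n$. We prove two results, one on the size of $\beta(X)$ and one on
the part of $X$ that carries it. Let $a(X)\in(0,\infty]$ be the least area of a
rational curve in $X$, with $a(X)=\infty$ if there is none.

\begin{thm}\label{thm:sharp}
$\displaystyle\beta(X)\le 2(n+1)\,\frac{\rho(X)}{a(X)}$.
\end{thm}

Equality holds for $\P^n$, so the constant is optimal in every dimension. The
case $a(X)=\infty$ shows that \emph{a compact K\"ahler manifold has
$\beta(X)>0$ if and only if it contains a rational curve}. The equivalence
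conjectured by Gromov therefore holds without projectivity.

\medskip

Next, let $Y_b$ be the union of the rational curves of area at most $b$. It is
a closed analytic subset of $X$, because the cycles of bounded area form a
compact complex space~\cite{Fuj78} in which the rational ones are a closed
analytic subset~\cite{Bar16}. It differs from $X$ unless $X$ is uniruled.

\begin{thm}\label{thm:local}
$\displaystyle\beta(X)=\lim_{b\to\infty}\beta(Y_b)$.
\end{thm}

For instance, the mean dimension of a K3 surface, or of a surface of general
type, is the supremum of those of its finite unions of rational curves.
Tsukamoto~\cite{Tsu08} had shown that $\beta(X)$ is carried by the locus where
the Albanese map is not an immersion. That locus contains every $Y_b$, and is
all of $X$ when $b_1(X)<2n$.

Both statements follow from one inequality, in which the empty system has mean
dimension zero.

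\begin{thm}\label{thm:main}
Let $b>0$, and let $Y\subset X$ be a closed analytic subset containing all
rational curves of area at most $b$. For every closed invariant set
$M\subset\B_1(X)$,
\[
\mdim(M:\C)\le\mdim\big(M\cap\B_1(Y):\C\big)+2(n+1)\,\frac{\rho(M)}{b}.
\]
\end{thm}

\noindent Indeed, take $M=\B_1(X)$, with $Y=\emptyset$ and $b\uparrow a(X)$ for
Theorem~\ref{thm:sharp}, and with $Y=Y_b$ for Theorem~\ref{thm:local}.

This is an analogue for entire curves of the bend-and-break bound of Miyaoka
and Mori~\cite{MM86}, with the optimal constant $n+1$ found by Jovinelly,
Lehmann and Riedl~\cite{JLR25}. On K\"ahler manifolds, rational curves have been
produced by Ou~\cite{Ou25} and, with the constant $n+1$, by Li, Sun, Wang and
Zhou~\cite{LSWZ26}. Those K\"ahler results start from some negativity of $K_X$.
Here we know only that a family of curves is topologically large. Its members
are not compact, their deformations may be obstructed, and the family need not
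contain any holomorphic disc. The techniques we borrow are credited where they
are used.

\section{Preliminaries}

\subsection{Brody curves}

We write $D(z,t)$ for discs in $\C$, $B(x,t)$ for balls of the distance $d_X$,
and $dd^c=2i\partial\bar\partial$. By convention $d_X(\cdot,\emptyset)=1$. For a
smooth map $g$ from a plane domain to $X$, put
$e_g=|dg|^2=\frac12(|\partial_xg|^2+|\partial_yg|^2)$. Its integral is the
\emph{energy}, and $g^*\omega=e_g\,dx\wedge dy$ when $g$ is holomorphic.

A partition of unity in the variable $x$ provides a number $s\in(0,1)$ and the
following objects on $B(x,10s)$, depending smoothly on $x\in X$:
\begin{itemize}
\item a $2$-bi-Lipschitz holomorphic chart $\ell_x$ with values in the unit ball
of $T_xX$, with $\ell_x(x)=0$ and $d\ell_x(x)=\mathrm{id}$;
\item a potential $\phi_x$, with $dd^c\phi_x=\omega$ and $|\phi_x|\le1/4$.
\end{itemize}
For $\xi\in T_xX$, we denote by $\hat\xi$ the vector field equal to the constant
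$\xi$ in the chart $\ell_x$ on $B(x,5s)$, and smoothly cut off outside. We also
fix a quasi-plurisubharmonic function $\Gamma=\log d_X+O(1)$ on $X\times X$,
obtained as usual from the exceptional divisor of the blow-up of the diagonal.

Fix $b_0\in(0,a(X))$. We need two standard bubbling estimates.

\begin{lem}\label{lem:bubble}
Let $g$ be a smooth solution of $\partial_\zb g=\nu(z,g)$, where $\nu(z,\cdot)$
is a vector field on $X$ and $\|\nu\|_{C^2}\le A$.
\begin{enumerate}
\item[(a)] If $g$ has energy at most $b_0$ on $D(z_0,t)$, with $t\le1$, then
$|dg|\le L/t$ on $D(z_0,t/2)$.
\item[(b)] Let $Y$ and $b$ be as in Theorem~\ref{thm:main}. If $g$ has energy at
most $b$ on $D(z_0,1/3)$ and $d_X(g(z_0),Y)\ge\sigma>0$, then $|dg|\le L'$ on
$D(z_0,1/L')$.
\end{enumerate}
Here $L$ depends only on $X,b_0,A$, and $L'$ only on $X,Y,b,\sigma,A$.
\end{lem}

\begin{proof}
If (a) fails, Brody's reparametrization~\cite{Bro78} gives solutions on larger
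and larger discs, with $|dg_j|\le2$, $|dg_j(0)|=1$ and $\nu_j\to0$. By elliptic
regularity a subsequence converges in $C^1$ to a nonconstant entire curve of
area at most $b_0$. It extends to $\P^1$, contradicting $b_0<a(X)$.

If (b) fails, with $z_0=0$, there are solutions with $|dg_j(z_j)|\to\infty$ and
$z_j\to0$. Their graphs have bounded area and are pseudoholomorphic for almost
complex structures which, after extraction, converge. By Gromov's compactness
theorem~\cite{IS00}, the limit contains a nontrivial connected tree of spheres
above $0$. Its image is a union of rational curves of total area at most $b$,
and it contains the limit points of $g_j(0)$. These points then lie in $Y$, a
contradiction.
\end{proof}

\subsection{Mean dimension}

Put $d_R(f,f')=\sup_{[0,R]^2}d_X(f,f')$. Let $\dim_\e(M,d_R)$ be the least
dimension of a finite polyhedron to which $M$ maps continuously with fibres of
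$d_R$-diameter at most $\e$. Then~\cite{Gro99,LW00}
\[
\mdim(M:\C)=\sup_{\e>0}\ \lim_{R\to\infty}\frac{\dim_\e(M,d_R)}{R^2}.
\]

Write $M_Y=M\cap\B_1(Y)$. Replacing $f(z)$ by $f(tz)$ and $\omega$ by
$\omega/t^2$ preserves the Brody condition and $\rho(M)$. It divides $b$ by $t^2$
and multiplies mean dimensions by $t^2$. Letting $t^2\uparrow b/\rho(M)$, we see
that Theorem~\ref{thm:main} reduces to the implication
\begin{equation}\label{eq:goal}
\rho(M)<b\quad\Longrightarrow\quad\mdim(M:\C)\le\mdim(M_Y:\C)+2(n+1).
\end{equation}
We assume $\rho(M)<b$ from now on, and fix an integer $m\ge2$ with
$m^2b_0\ge b$.

A \emph{cell} is a unit square with vertices in $\Z[i]$. Its \emph{core} is the
closed concentric disc of radius $1/10$. A cell is \emph{$\sigma$-good} for $f$
if $d_X(f(z),Y)\ge\sigma$ at some point $z$ of its core, and
\emph{$\sigma$-bad} otherwise. Let $\gap(f)$ be the maximum of $d_X(f,Y)$ on the
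core of $[0,1]^2$. This function is continuous on $M$. Since $Y$ is analytic, it
vanishes exactly on $M_Y$.

\subsection{Monge--Amp\`ere masses}

We use the calculus of Bedford and Taylor~\cite{BT82} and the comparison theorem
for Lelong numbers~\cite[Chapter III]{Dem}. In the next lemma the dimension is
$d\ge1$, and $\varphi,\varphi',\varphi_1,\varphi_2,\chi$ are continuous
plurisubharmonic (psh) functions. What matters is that the constants are at
worst exponential in $d$.

\begin{lem}\label{lem:MA}
\begin{enumerate}
\item[(a)] If $0\le\varphi\le A$ on a ball of a normed space, the mass of
$(dd^c\varphi)^d$ on the concentric ball of half the radius is at most $(10A)^d$.
\item[(b)] If $\varphi=\max(\varphi_1,\varphi_2)$, then
$(dd^c\varphi)^d\le d\cdot dd^c\varphi\wedge(dd^c(\varphi_1+\varphi_2))^{d-1}$.
\item[(c)] If $\varphi\le\varphi'$, $\chi\ge0$, and $K$ is a compact set containing
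$\supp\chi\cap\supp(\varphi'-\varphi)$, then
$\int_K\chi(dd^c\varphi)^d\le\int_K\chi(dd^c\varphi')^d$.
\item[(d)] Let $\Psi$ be a holomorphic map from an open set of $\C^d$ to a Banach
space. Let $O$ be a relatively compact component of $\{|\Psi|<1/2\}$ containing
a point $x_0$ with $|\Psi(x_0)|\le1/100$. Then
$\int_O\big(dd^c\max(\log|\Psi|,-4)\big)^d\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The relative extremal function of the half ball in the unit ball is
$\max(\log\|x\|/\log2,-1)$. So its capacity is $(2\pi/\log2)^d\le10^d$, whatever
the norm.

(b) For smooth $\varphi_i$, the Levi form of
$\e\log(e^{\varphi_1/\e}+e^{\varphi_2/\e})$ is $\gamma+\gamma'$, where
$0\le\gamma\le dd^c(\varphi_1+\varphi_2)$ and $\gamma'\ge0$ has rank at most one.
Hence $(\gamma+\gamma')^d\le d(\gamma+\gamma')\wedge\gamma^{d-1}$. Now pass to
uniform limits.

(c) With $\Theta=\sum_j(dd^c\varphi)^j\wedge(dd^c\varphi')^{d-1-j}$, the
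difference of the two sides is
\[
\int\chi\,dd^c(\varphi'-\varphi)\wedge\Theta
=\int(\varphi'-\varphi)\,dd^c\chi\wedge\Theta\ge0 .
\]
To justify the integration by parts, multiply both $\chi$ and $\varphi'-\varphi$
by a cutoff equal to $1$ near $K$. This changes neither integrand, since one of
the two functions vanishes near each point outside $K$.

(d) For small $\e>0$, the psh function
$y=\frac12\log\frac14\big(|\Psi-\Psi(x_0)|+\e|x-x_0|\big)$ is larger than
$\log|\Psi|$ where $|\Psi|=1/10$, and smaller near $\partial O$. Take $y$ where
$|\Psi|\le1/10$, and $\max(y,\log|\Psi|)$ on the rest of $O$. By Stokes' formula
this psh function has the same total mass as $\max(\log|\Psi|,-4)$. Its isolated
pole at $x_0$ contributes at least $\pi^d$.
\end{proof}

\section{Deformations}

The strategy is as follows. We place a large square piece of a Brody curve in a
finite-dimensional manifold $\M$ of almost holomorphic maps. In each good cell
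we monitor $n+1$ parameters: a point of the curve and a value of its potential.
The energy available does not suffice for a rational curve to break off in
every cell. A maximum principle then shows that, while these parameters and the
defect of holomorphy stay small, one can leave $\M$ only by forming bubbles
away from the monitored points. Such bubbles are poles of a psh function, so
they will not disturb the count of Section~\ref{sec:count}.

Fix $\sigma\in(0,1]$, an integer $R\ge30$ and a curve $f_0\in M$. Put
\[
N=R^2,\qquad\Sigma=(0,R)^2,\qquad\Sigma_t=(t,R-t)^2\quad(t\in\R).
\]
The letters $C$ and $c$ denote positive constants that may depend on
$X,\omega,M,Y,b,\sigma$, but \emph{never on $R$ or $f_0$}.

\subsection{Construction of $\M$}

We close up the source into the torus $\T=\C/10R\,\Z[i]$. Let
$g_0(z)=f_0(\chi(|z|/R)z)$ on $[-5R,5R]^2$, where $\chi$ is a fixed cutoff equal
to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. This is a smooth map $\T\to X$ with
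uniformly bounded derivatives, equal to $f_0$ on $\Sigma_{-5}$.

Choose a set $\Lambda$ of \emph{nodes} in the cells of $\overline\Sigma_5$. In a
cell that is $\sigma$-good for $f_0$, take one point $\lambda$ of the core with
$d_X(f_0(\lambda),Y)\ge\sigma$. In a bad cell, take the centres of its $m^2$
subsquares of side $1/m$. Let $\Lambda'$ consist of $\Lambda$ and the centres of
the cells of $\T\setminus\Sigma$.

The construction depends on parameters $W,h,\e_V,\A_0,\delta$. They will be fixed
in this order, independently of $R$ and $f_0$. Here $\A_0$ is a
finite-dimensional complex subspace of $C_c^\infty(D(0,h))$. The others are
positive numbers, with $h\le1/(100m)$. We call the discs $D(\lambda,h)$,
$\lambda\in\Lambda'$, the \emph{holes}, and put
\[
Z=(\T\setminus\Sigma_{10})\cup\bigcup_{\lambda\in\Lambda}\overline D(\lambda,4h),
\qquad
\A=\bigoplus_{\lambda\in\Lambda'}\A_0\otimes T_{g_0(\lambda)}X ,
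\]
where $\A$ carries the sup norm. As in Kuranishi's method, $\A$ absorbs the
obstructions. We consider the pairs $(g,\alpha)$, with $\alpha\in\A$ and
$g:\T\to X$ smooth, such that $d_X(g,g_0)<s$ on $Z$ and
\begin{equation}\label{eq:CR}
\partial_\zb g=\nu_\alpha(z,g),\qquad
\nu_\alpha(z,\cdot)=\widehat{\partial_\zb g_0(z)}
+\sum_{\lambda\in\Lambda'}\widehat{\alpha_\lambda(z-\lambda)} .
\end{equation}
The field $\nu_\alpha(z,\cdot)$ is holomorphic near $g(z)$. The map $g$ is
holomorphic on $\Sigma$ outside the holes, and $(g_0,0)$ is a solution.

\medskip

We now attach a potential to $g$. Let $\chi_\lambda$ be a cutoff equal to $1$ on
$D(\lambda,2h)$ and supported in $D(\lambda,3h)$. Let $\chi_\infty$ be a cutoff
equal to $1$ outside $\Sigma_1$ and to $0$ on $\Sigma_2$. Near the graph of $g$
over $\overline\Sigma$, put
\[
U(z,x)=\sum_{\lambda\in\Lambda}\chi_\lambda(z)\phi_{g_0(\lambda)}(x)
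+\chi_\infty(z)\phi_{g_0(z)}(x),\qquad\Omega=\omega-dd^cU .
\]
The closed $(1,1)$-form $\Omega$ vanishes identically over the discs
$D(\lambda,2h)$, $\lambda\in\Lambda$. It also vanishes on the fibres over a
neighbourhood of $\partial\Sigma$. Write $\mu_g\,dx\wedge dy$ for its pull-back by
the graph of $g$.

Let $V$ be a smooth function with $0\le V\le\e_V$, supported in the holes of
$\Sigma$, and equal to $\e_V$ on each $D(\lambda,h/2)$, $\lambda\in\Lambda$. Define
$v$ and $w$ on $\overline\Sigma$ by
\begin{equation}\label{eq:v}
\Delta v-Vv=\mu_g-\mu_{g_0},\quad v|_{\partial\Sigma}=0,\qquad
w=v+U(z,g)-U(z,g_0).
\end{equation}

The term $V$ makes this Dirichlet problem uniform in $R$. Take a smooth,
compactly supported radial function $\theta_0$ with $\Delta\theta_0\ge0$ for
$|z|\ge h/2$ and $\Delta\theta_0\ge1$ for $h/2\le|z|\le10$. Then
$\theta=\sum_{\lambda\in\Lambda'}\theta_0(z-\lambda)$ is bounded in $C^2$, and
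$\Delta\theta\ge1$ outside the discs $D(\lambda,h/2)$. So
$(V-\Delta)(C-\theta)\ge1$ on $\Sigma$ for large $C$, and the maximum principle
gives
\begin{equation}\label{eq:max}
\sup_\Sigma|y|\le C\sup_\Sigma|\Delta y-Vy|\qquad
\text{whenever }y|_{\partial\Sigma}=0 .
\end{equation}

Finally put
\begin{align*}
\Phi&=\delta^{-1}\big(\alpha,\ \ell_{g_0}(g)|_{\T\setminus\Sigma_{10}}\big),\\
\tau&=-2+\frac{100}{\min(s,\sigma)}\ \max_{\lambda\in\Lambda}\
\max\big(|\ell_{g_0(\lambda)}(g(\lambda))|,\ |v(\lambda)|\big),
\end{align*}
where $\Phi$ is measured in the sup norm. We define $\M$, with the uniform
topology, as the set of pairs $(g,\alpha)$ as above such that
\[
|\Phi|<2,\qquad\tau<1,\qquad
|v|<W\ \text{ on }\ \bigcup_{\lambda\in\Lambda}\overline D(\lambda,h).
\]

\subsection{Growth of the potential}

This is the bend-and-break step. It shows that, among the inequalities defining
$\M$, only those on $\Phi$ and $\tau$ can come close to equality.

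\begin{prop}\label{prop:apriori}
One can choose $W,h,\e_V$ and constants $C_1$, $L_0\ge1$, with
$\pi h^2L_0^2\le b_0/2$, so that the following holds. For every $\A_0$ and every
small enough $\delta$, each $(g,\alpha)\in\M$ satisfies:
\begin{enumerate}
\item[(a)] $w\le C_1$, and $g$ has energy at most $C$ on each unit disc of $\T$,
with $C$ independent of $\A_0$;
\item[(b)] $|dg|\le L_0$ on $\T\setminus\Sigma_9$ and on the discs
$D(\lambda,10h)$, $\lambda\in\Lambda$;
\item[(c)] $d_X(g,g_0)\le s/2$ on $Z$, and $|v|\le W/2$ on the holes of $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
For small $\delta$, the part of $\nu_\alpha$ coming from $\alpha$ has $C^2$ norm at
most $1$. So Lemma~\ref{lem:bubble} applies with constants independent of all our
parameters.

Outside the holes, $\Delta w=e_g-e_{g_0}$. In a hole,
$\Delta w=Vv+\Delta(\phi_{g_0(\lambda)}\circ g)-e_{g_0}$. As $g$ maps
$D(\lambda,4h)$ into one chart, interior estimates bound $|dg|$ on the hole in
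terms of $h$. Then \eqref{eq:CR} gives
$|\Delta(\phi_{g_0(\lambda)}\circ g)-e_g|\le C(h)\|\alpha\|_{C^1}$ there. Whatever
$W$ and $h$ are, we can therefore take $\e_V$ and $\delta$ so small that
\begin{equation}\label{eq:w}
|\Delta w-e_g+e_{g_0}|\le\e_1:=\min\Big(1,\frac{b-\rho(M)}2\Big),
\qquad|Vv|\le1 .
\end{equation}
In particular $\Delta w\ge-2$. Moreover $|w|\le1$ on $\partial\Sigma$. Since
$\tau<1$, at each node $\lambda\in\Lambda$ we have $|v(\lambda)|\le1/2$,
$|w(\lambda)|\le1$ and $d_X(g(\lambda),g_0(\lambda))\le\min(s,\sigma)/10$. Until we
choose $h$ and $W$ below, we use only these facts, so no constant depends on the
parameters.

Let $z_0$ be a maximum point of $w$, with $w(z_0)\ge2$, and let $R_1$ be a large
constant. Suppose first that $z_0$ is within $R_1+10$ of $\partial\Sigma$. Extend
$\max(w,2)$ by the constant $2$ outside $\Sigma$; its Laplacian is still at least
$-2$. At least a third of the circle of centre $z_0$ and radius $2(R_1+10)$ lies
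outside $\Sigma$. The submean inequality gives
$w(z_0)\le\frac23w(z_0)+\frac23+2(R_1+10)^2$, which bounds $w(z_0)$.

Otherwise $D(z_0,R_1)\subset\Sigma_{10}$. Jensen's formula at the maximum and
\eqref{eq:w} give
\[
\int_{D(z_0,R_1)}\log\frac{R_1}{|z-z_0|}\;e_g
\le\big(\rho(M)+\e_1+o(1)\big)\frac{\pi R_1^2}2 ,
\]
where $o(1)\to0$ as $R_1\to\infty$, uniformly in $f_0$ and $z_0$. If every cell in
this disc had energy greater than $b$, the left side would be at least
$(b-o(1))\pi R_1^2/2$. So for $R_1$ large, some cell in the disc has energy at
most $b$.

If this cell is good, Lemma~\ref{lem:bubble}(b) applies at its node. If it is
bad, one of its subsquares has energy at most $b_0$, and
Lemma~\ref{lem:bubble}(a) applies at the centre of that subsquare. Either way,
$|dg|\le C$ on a disc $D(\lambda,c)\subset D(z_0,R_1)$ with $\lambda\in\Lambda$. On
this disc $\Delta w\le C$. As $w(\lambda)\le1$, the mean of $w$ on it is at most
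$C$. On the other hand $w(z_0)-w$ is nonnegative, and the submean inequality
gives $\int_{D(z_0,R_1)}(w(z_0)-w)\le R_1^4$. Together these bound $w(z_0)$, so
$w\le C_1$ for some $C_1\ge2$.

Now apply Jensen's formula at any node $\lambda\in\Lambda$:
\[
\int_{D(\lambda,4)}\log\frac4{|z-\lambda|}\;e_g\le2\pi(C_1+1)+16\pi .
\]
This bounds the energy on the discs $D(\lambda,2)$, which cover $\Sigma_5$. It
also gives a constant $t_0$ such that $D(\lambda,t_0)$ has energy at most $b_0$.
Hence $|dg|\le L_0$ on $D(\lambda,t_0/2)$. Outside $\Sigma_{10}$, the map $g$ is
$s$-close to $g_0$, so it sends discs of a fixed radius into charts. After
enlarging $L_0$, interior estimates give $|dg|\le L_0$ outside $\Sigma_9$.

Choose $h$ with $20h\le t_0$, $100hL_0\le s$ and $\pi h^2L_0^2\le b_0/2$. Then (a),
(b) and, for $\delta\le s/8$, the first half of (c) hold. On $D(\lambda,2h)$ we
have $|\Delta v|=|Vv|\le1$ and $v\le C_1+1$, with $|v(\lambda)|\le1$. Harnack's
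inequality gives $|v|\le5(C_1+10)$ on $D(\lambda,h)$, and we take
$W=10(C_1+10)$.
\end{proof}

Away from the nodes, $g$ may still be close to bubbling. We measure this by
\[
r(z)=r_g(z)=\sup\Big\{t\le h\ :\ \int_{D(z,t)}e_g\le b_0\Big\}.
\]
This function is positive and $1$-Lipschitz, and $|dg|\le L/r(z)$ on
$D(z,r(z)/2)$. By (b), if $r(z)<h$ then $D(z,2h)$ lies in $\Sigma_8$ and misses
the discs $D(\lambda,4h)$.

Fix a kernel $G\ge0$, supported in the unit disc, smooth away from $0$, and equal
to $\frac1{2\pi}\log\frac1{|z|}$ for $|z|\le1/2$. Put $u=u_g=-G*e_g\le0$ on $\T$.
Then
\begin{equation}\label{eq:u}
|\Delta u-e_g|\le C,\qquad|\nabla u|\le C/r,\qquad
C\log r\le u\le c\log r+C .
\end{equation}
The first three inequalities follow from (a) and the gradient bound, splitting
the convolution at distance $r(z)/2$ from $z$. The last holds because
$D(z,r(z))$ has energy $b_0$ whenever $r(z)<h$.

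\subsection{Control of the charts}

Fix $(g,\alpha)\in\M$, and write nearby pairs as
$(\ell_g^{-1}(\xi),\alpha+\beta)$, with $\xi$ a section of $g^*TX$. In holomorphic
coordinates $\ell_x^{-1}(\xi)=x+\xi+O(|\xi|^2)$, and this is holomorphic in $\xi$.
Equation~\eqref{eq:CR} thus becomes
\[
\cD(\xi,\beta)+\cQ(\xi,\beta)=0,\qquad
\cD(\xi,\beta)=\nabla_\zb\xi+H\xi-\hat\beta(z,g).
\]
Here $\nabla$ is the Chern connection, $H$ is a uniformly bounded complex linear
endomorphism, and $\hat\beta=\sum\widehat{\beta_\lambda(z-\lambda)}$. The term $\cQ$
involves no derivative of $(\xi,\beta)$, is holomorphic in $(\xi,\beta)$, and
satisfies $|\cQ|\le Cr^{-1}(|\xi|+|\hat\beta|)^2$ pointwise.

Let $C_X$ be such that the curvature of $g^*TX$ is bounded by $C_Xe_g$. By
\eqref{eq:u} we can fix $\kappa\ge2C_X$ with $e^{\kappa u}\le Cr^4$. On continuous
sections we use the norms
\[
\|(\xi,\beta)\|_g=\sup\big(re^{-\kappa u}|\xi|\big)+|\beta|,\qquad
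\|\zeta\|'_g=\sup\big(e^{-\kappa u}|\zeta|\big).
\]

\begin{lem}\label{lem:inverse}
For a suitable $\A_0$, the operator $\cD$ has a complex linear right inverse
$\cS$ with $\|\cS\zeta\|_g\le C\|\zeta\|'_g$.
\end{lem}

\begin{proof}
We follow H\"ormander's method. For a cell $Q$ of $\T$, let $d_Q$ be the distance
to $Q$, smoothed at unit scale. We work in $L^2(e^{-\varpi})$, with
$\varpi=2\kappa u+\kappa'\theta-d_Q$. The Bochner--Kodaira identity and
\eqref{eq:u} give, for a smooth section $y$,
\[
\|\nabla_\zb^*y\|^2\ge\|\nabla_\zb y\|^2
+\int\Big(\frac{\kappa'}4\Delta\theta-C\Big)|y|^2e^{-\varpi},
\]
with $C$ independent of $\kappa'$. Fix $\kappa'$ large compared with $C$ and
$\sup|H|^2$. As $\Delta\theta\ge1$ outside the holes,
\[
\|y\|^2+\|\nabla_\zb y\|^2+\|\nabla_\zb^*y\|^2
\le C\|(\nabla_\zb+H)^*y\|^2+C\|y\|^2_{\rm holes}.
\]
On the holes, $dg$ and $\nabla\varpi$ are bounded. So the left side controls the
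weighted $H^1$ norm of $y$ there.

Give $\A$ the Hilbert norm whose square is
$\sum\|\beta_\lambda\|_{L^2}^2e^{-\varpi(\lambda)}$. Up to sign, the
$\A$-component of $\cD^*y$ consists of the orthogonal projections on $\A_0$ of the
functions $\langle y,\hat\xi_j(g)\rangle e^{\varpi(\lambda)-\varpi}$, where
$(\xi_j)$ is an orthonormal basis of $T_{g_0(\lambda)}X$. By Rellich's theorem,
given $\e>0$, we can choose $\A_0$ so that every function in the unit ball of
$H^1(D(0,h))$ is $\e$-close in $L^2$ to its projection. Then
\[
\|y\|^2_{\rm holes}\le C\e^2\|y\|^2_{H^1({\rm holes})}+C\|\cD^*y\|^2 .
\]
None of these constants depends on $\A_0$, provided $\delta$ is then taken small.
For small $\e$ we obtain $\|y\|\le C\|\cD^*y\|$. So $\cD$ has a right inverse
$\cS_Q$ of norm at most $C$ between these Hilbert spaces.

Put $(\xi,\beta)=\cS\zeta=\sum_Q\cS_Q(\mathbf 1_Q\zeta)$, and suppose
$\|\zeta\|'_g\le1$. Each $\mathbf 1_Q\zeta$ has bounded Hilbert norm, and
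$\sum_Qe^{-d_Q/2}\le C$. Hence $|\beta|\le C$, and $e^{-\kappa u}\xi$ is bounded in
$L^2$ on every unit disc. On $D(z,r(z)/2)$ the function $u$ has bounded
oscillation, and the rescaled operator has bounded coefficients. The interior
estimate on this disc gives $|\xi(z)|\le Ce^{\kappa u(z)}/r(z)$.
\end{proof}

All the parameters are now fixed.

\begin{lem}\label{lem:chart}
The space $\M$ is a complex manifold whose components have dimension at most
$CN$. The pair $(g,\alpha)$ depends holomorphically on the point. If
$|\Phi|\le1$ and $\tau\le0$ at $(g,\alpha)$, then $x\mapsto x+\cS\cQ(x)$, where
$x=(\xi,\beta)$, is a $2$-bi-Lipschitz chart from a neighbourhood of $(g,\alpha)$
in $\M$ onto the ball of a fixed radius $c_0$ in $(\ker\cD,\|\cdot\|_g)$.
\end{lem}

\begin{proof}
Since $e^{\kappa u}\le Cr^4$ and $r=h$ on the holes, we have
$\|\cQ(x)\|'_g\le C\|x\|_g^2$. The holomorphic map $x\mapsto x+\cS\cQ(x)$ is
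therefore invertible and $2$-bi-Lipschitz on a ball of uniform radius. It
identifies the weak solutions of $\cD x+\cQ(x)=0$ with the small elements of
$\ker\cD$, and these solutions are smooth by elliptic regularity. By
Riemann--Roch, $\dim\ker\cD=\dim\A+\deg g^*TX\le CN$.

It remains to see that these solutions belong to $\M$. If $\|x\|_g\le\e$, then
$|\xi|\le C\e r^3$, and interior estimates at scale $r$ give
$|\nabla\xi|\le C\e r^2$. As $|dg|\le L/r$, the density $\mu_g$ changes by at most
$C\e$. By \eqref{eq:max}, so does $v$. The inequalities defining $\M$ are thus
preserved for small $\e$. By Proposition~\ref{prop:apriori}(c), they are preserved
for a uniform $\e$ when $|\Phi|\le1$ and $\tau\le0$.
\end{proof}

\subsection{Bubbles}

Let $\cE(y)=\int_\Sigma\big(|\nabla y|^2+V|y|^2\big)$. The quantity $\cE(v)$ is a
screened Coulomb energy of $g^*\omega-f_0^*\omega$, and it becomes infinite when a
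bubble forms. The Green energy of a holomorphic disc serves a similar purpose
in~\cite{LSWZ26}.

\begin{lem}\label{lem:psh}
The functions $v(\lambda)$, $\lambda\in\Lambda$, are pluriharmonic on $\M$. For a
large constant $C_2$, the function $\psi=C_2\int_\Sigma w-\cE(v)$ is psh on $\M$,
and $\psi\le C_1C_2N$.
\end{lem}

\begin{proof}
Take a holomorphic disc $t\mapsto(g_t,\alpha_t)$ in $\M$, and put
$\dot g=\partial_tg_t$. The map $(z,t)\mapsto(z,g_t(z))$ is holomorphic except
over the holes, where $\Omega$ vanishes. So it pulls $\Omega$ back to a closed
$(1,1)$-form
\[
\tfrac i2\big(\mu\,dz\wedge d\zb+\gamma\,dt\wedge d\zb
+\bar\gamma\,dz\wedge d\tb+q\,dt\wedge d\tb\big),\qquad\mu=\mu_{g_t}.
\]
Closedness gives $\mu_t=\gamma_z$ and $\mu_{t\tb}=\frac14\Delta q$, where
subscripts denote derivatives. Since $q$ vanishes on $\partial\Sigma$ and on
$\supp V$, uniqueness in \eqref{eq:v} gives
\[
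v_{t\tb}=\tfrac14q,\qquad w_{t\tb}=\tfrac14|\dot g|^2 .
\]
In particular $v(\lambda)_{t\tb}=0$.

As $v_t$ vanishes on $\partial\Sigma$, we have
$\|\partial_\zb v_t\|_{L^2}=\frac12\|\nabla v_t\|_{L^2}$. Hence
\[
\cE(v_t)=-\int\overline{v_t}\,\gamma_z=\int\gamma\,\overline{\partial_\zb v_t}
\le\tfrac12\|\gamma\|_{L^2}\,\cE(v_t)^{1/2}.
\]
It follows that
\[
\cE(v)_{t\tb}=2\cE(v_t)-2\int v_{t\tb}\,(\mu-\mu_{g_0})
\le\frac12\int\big(|\gamma|^2-q\mu+q\mu_{g_0}\big).
\]
Away from the supports of the cutoffs, $\Omega=\omega$, so $|\gamma|^2\le q\mu$ and
the integrand is at most $|\dot g|^2$. On these supports $|dg|\le L_0$, and the
integrand is at most $C|\dot g|^2$. Thus $\psi_{t\tb}\ge0$ for large $C_2$. The
upper bound on $\psi$ comes from $w\le C_1$.
\end{proof}

The charts of Lemma~\ref{lem:chart} shrink near a bubble, but a lower bound on
$\psi$ limits the number of charts needed. We call \emph{half chart} the part of
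such a chart corresponding to the ball of radius $c_0/2$.

\begin{lem}\label{lem:cover}
For each $A>0$, the set $K_A=\{|\Phi|\le1,\ \tau\le0,\ \psi\ge-AN\}$ is compact
and is covered by $C^N$ half charts, with $C$ depending also on $A$.
\end{lem}

\begin{proof}
Let $(g,\alpha)\in K_A$, so that $\cE(v)\le CN$. Choose points $z_1,z_2,\dots$
successively, and put $r_i=r(z_i)$. The point $z_i$ minimizes $r(z)$ among the
$z$ such that $D(z,r(z))$ misses the previous discs $D(z_j,r_j)$. We stop when
the minimum is $h$. The discs $D(z_i,r_i)$ are disjoint and have energy $b_0$, so
each cell contains at most $C$ of the $z_i$. If $r(z)<h$, some $i$ satisfies
\begin{equation}\label{eq:vitali}
r_i\le r(z),\qquad|z-z_i|\le2r(z).
\end{equation}
Hence $r(z)$ equals $\min\big(h,\min_i(r_i+|z-z_i|)\big)$ up to a factor $3$.

On $D(z_i,h)$ we have $\Delta v=e_g-e_{g_0}$. The flux of $\nabla v$ through each
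circle of centre $z_i$ and radius in $[r_i,h]$ is thus at least $b_0/2$. This
gives $\int_{D(z_i,h)}|\nabla v|^2\ge\frac{b_0^2}{8\pi}\log(h/r_i)$. As these
discs have bounded overlap,
\begin{equation}\label{eq:depth}
\sum_i\log(1/r_i)\le CN,\qquad\text{and so}\qquad\int_\T r^{-2}\le CN .
\end{equation}
For fixed $R$, the maps in $K_A$ therefore have bounded gradient and are
precompact in $C^\infty$. Their limits lie in $\M$ by
Proposition~\ref{prop:apriori}(c), so $K_A$ is compact.

We now partition $K_A$ in three steps.

First, record the number of $z_i$ in each cell, the integers
$\lceil\log_2(1/r_i)\rceil$, and each $z_i$ up to an error $r_i$. By
\eqref{eq:depth} there are at most $C^N$ possibilities. Within one class the
functions $r_g$ agree up to a bounded factor. From now on $r$, $z_i$ and $r_i$
refer to one fixed member of the class.

Second, let $l$ be a large integer. Each member of the class maps $D(z_i,cr_i)$
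into a chart of a fixed finite atlas of $X$. Record this chart, and the Taylor
coefficients of order less than $l$ of $\zeta\mapsto g(z_i+cr_i\zeta)$ up to an
error $r_i^l$. By \eqref{eq:depth} there are at most $C(l)^N$ possibilities. Two
maps $g,g'$ with the same record are $C(l)r_i^l$-close on $D(z_i,cr_i^2)$. They
are holomorphic on $D(z_i,2h)$, where by \eqref{eq:u} the function
\[
y=\Gamma(g,g')+C(u_g+u_{g'})+C'|z-z_i|^2
\]
is subharmonic and bounded above, for suitable $C$ and $C'$. The maximum
principle on the annulus $cr_i^2\le|z-z_i|\le h$ gives
$y\le\frac l2\log(r_i+|z-z_i|)+C(l)$ on $D(z_i,h)$. With \eqref{eq:vitali} and
\eqref{eq:u}, we obtain
\[
d_X(g,g')\le C(l)\,r^{\,l/2-C_3},\qquad\text{with $C_3$ independent of $l$,}
\]
wherever $r<h/2$. Elsewhere this bound is trivial. Fix $l$ so large that it
implies $d_X(g,g')\le Ce^{2\kappa u_g}$ on $\T$.

Third, let $\e>0$. Record $\alpha$, and the values of $g$ on a net of local mesh
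$\e r$, all up to an error $\e$. By \eqref{eq:depth} the net has at most
$C\e^{-2}N$ points, so there are at most $C(\e)^N$ possibilities. Two maps with
the same record are $C\e$-close everywhere.

The geometric mean of the last two bounds is
$d_X(g,g')\le C\sqrt\e\,e^{\kappa u_g}$. For a small fixed $\e$, each final class
therefore lies in the half chart centred at any of its members.
\end{proof}

\section{Counting}\label{sec:count}

We now show that the image of $M$ under more than $2(n+1)$ real measurements per
cell has very small volume. We count the points of a fine grid in this image.
Each of them creates a well of a psh function and uses up a unit of
Monge--Amp\`ere mass. Counting points by the mass of a positive current is an idea
that goes back to Bombieri~\cite{Bom70}.

\subsection{Discretization}

A \emph{test} is a pair $j=(z_j,c_j)\in\C\times X$. Its value on a curve $f$ is
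\[
x_j(f)=|\ell_{c_j}(f(z_j))|^2,\qquad\text{defined when }d_X(f(z_j),c_j)\le s .
\]
For a finite set $S$ of tests, let $M_S\subset M$ be the compact set where they
are all defined, and let $x_S:M_S\to\R^S$ collect their values.

\begin{prop}\label{prop:volume}
For each $\sigma\in(0,1]$ there is $C_\sigma\ge1$, and for each $p\ge2$ there is
$C_{\sigma,p}\ge1$, with the following property. Let $R\ge30$, and let $S$ be a
set of tests located in $\Sigma$. Let $M'\subset M_S$ be the compact set of curves
having at most $N'$ cells in $\overline\Sigma$ that are $\sigma$-bad. Then
\[
\vol x_S(M')\le C_\sigma^N\;C_{\sigma,p}^R\;p^{\,2(n+1)(N+m^2N')-\#S}.
\]
\end{prop}

The essential point is that $C_\sigma$ does not depend on $p$.

\begin{proof}
By averaging over $y\in[0,1)^S$, it suffices to show that $x_S(M')$ contains at
most $C^NC(p)^Rp^{2(n+1)(N+m^2N')}$ points of each grid $p^{-1}(y+\Z^S)$.

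Let $\e>0$ be small and independent of $p$, and let $\eta>0$ be very small
depending on $p$. The curves are $1$-Lipschitz, so $M'$ splits into $C^NC(p)^R$
classes whose members are $\e$-close on $\Sigma_{-2}$ and $\eta$-close on
$\Sigma_{-2}\setminus\Sigma_{10}$. A similar localization is used
in~\cite{Tsu18}. Fix a class and a member $f_0$, and construct $\M$. Put
\[
k=2(n+1)\#\Lambda\le2(n+1)(N+m^2N').
\]
We shall prove that this class accounts for at most $C^Np^{k+1}$ grid points.

\medskip\noindent\emph{The central chart.}
At $(g_0,0)$ we have $r=h$, $v=0$, $\Phi=0$ and $\tau=-2$. The norm
$\|\cdot\|_{g_0}$ is uniformly equivalent to the sup norm. Let $B$ be a ball of
small fixed radius in the chart at this point, with coordinate $\mathbf x$ scaled
so that $B=\{\|\mathbf x\|<1\}$. By the proof of Lemma~\ref{lem:chart}, we may
assume that on $\overline B$ the maps $g$ are uniformly Lipschitz and $s$-close to
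$g_0$, that $\tau\le-1$, and that $v$ and $\mu_g$ are bounded. Then $\psi\ge-CN$
there, since $\cE(v)=-\int v(\mu_g-\mu_{g_0})$.

If a map of $\overline B$ is very close to $g_0$ on $Z$, then it is close to $g_0$
everywhere, uniformly in $R$ and $f_0$. This follows from normal families and the
identity theorem, applied in each cell of $\overline\Sigma_{10}$ with its holes
removed. So for a large constant $C$, the holomorphic map
\[
F=C\big(\alpha,\ \ell_{g_0}(g)|_Z\big),
\]
defined on all of $\M$, satisfies $|F|\ge e$ on $\partial B$. Let $C_4\ge e$ be a
constant bounding $|F|$ on $\M$. By the Schwarz lemma, $|F|\le C_4\|\mathbf x\|$ on
$B$.

Let $f$ belong to the class. Put $x=(\chi\,\ell_{g_0}(f),0)$, where $\chi$ is a
cutoff equal to $1$ on $\Sigma_{-1}$ and supported in $\Sigma_{-2}$. Since $f$ is
holomorphic, $|\cD x+\cQ(x)|\le C\eta$. Thus $x-\cS\cD x\in\ker\cD$ is
$C\eta$-close to $x+\cS\cQ(x)$. It defines a point $\tilde f\in B$ that is
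$C\eta$-close to $x$. In particular the map underlying $\tilde f$ is $C\eta$-close
to $f$ on $\Sigma$, and
\begin{equation}\label{eq:marked}
\|\mathbf x(\tilde f)\|\le C(\e+\eta),\qquad|\Phi(\tilde f)|\le C\eta .
\end{equation}

\medskip\noindent\emph{Doubling.}
To make the tests holomorphic, let $\cN$ be the product of the component of $\M$
containing $B$ with its complex conjugate. Its dimension is $d\le CN$. We extend
$\Phi$, $F$ and $\mathbf x$ to $\cN$ by taking pairs, with the second entry
conjugated and the max norm. We extend $\tau$ by taking the maximum and $\psi$ by
taking the sum, and we write $B$ for $B\times B$. On $B$, each test extends to the
holomorphic function
\[
x_j(g,g')=\big\langle\ell_{c_j}(g(z_j)),\ell_{c_j}(g'(z_j))\big\rangle,
\qquad|x_j|\le1 .
\]
By Lemma~\ref{lem:psh}, $\tau$ is locally a convex function of $k$ holomorphic
functions. So $\tau^+=\max(\tau,0)$ is psh, and every Monge--Amp\`ere product
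containing $(dd^c\tau^+)^{k+1}$ vanishes.

\medskip\noindent\emph{The wells.}
Put $P_0=\pi p+\log C_4+4$ and $P=P_0\log C_4$, so that $P_0\le P\le Cp$. On
$\overline B$ consider, with the max norm,
\[
\Psi=\Big(\big(\sin\pi(px_j-y_j)\big)_{j\in S},\ \ eC_4\,\mathbf x,\ \ e^P\Phi\Big).
\]
The components of $\{|\Psi|<1/2\}$ are relatively compact in $B$. Call such a
component a \emph{well} if $|\Psi|\le1/100$ at one of its points. Choose $\e$, and
then $\eta$, small enough. By \eqref{eq:marked}, $(\tilde f,\tilde f)$ then lies in
a well whenever $x_S(f)$ is a grid point. Different grid points give different
wells, because $|\sin\pi\zeta|\ge1$ on the lines
$\operatorname{Re}\zeta\in\frac12+\Z$. It remains to count the wells, and we may
assume $d\ge1$.

Define on $\cN$
\[
\varphi=\max\big(-4,\ \ P+\log|\Phi|,\ \ P+(P+4)\tau,\ \ P_0\log|F|,\ \
\log|\Psi|\big),
\]
omitting the last term outside $B$. The first two entries of $\Psi$ are smaller
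than $e^{P_0-1}$, so the term $P_0\log|F|$ dominates them near $\partial B$. Hence
$\varphi$ is continuous and psh on $\cN$. In a well we have $\tau\le-1$ and
$|F|\le1/e$, so $\varphi=\max(\log|\Psi|,-4)$. By Lemma~\ref{lem:MA}(d), each well
has mass at least $1$ for $(dd^c\varphi)^d$.

On the other hand, the function
\[
\varphi'=\max(\varphi,P)=P+\max\big(\log^+|\Phi|,\ (P+4)\tau^+\big)
\]
no longer involves the tests. Let $\chi=\max(0,\psi/N+C)$, with $C$ such that
$\chi\ge1$ on $B$. This function is psh and bounded by a constant. For a suitable
constant $A$, the compact set $K=(K_A\times K_A)\cap\cN$ contains the wells and
$\supp\chi\cap\supp(\varphi'-\varphi)$. Lemma~\ref{lem:MA}(c) gives
\[
\#\{\text{wells}\}\le\int_K\chi(dd^c\varphi)^d\le C\int_K(dd^c\varphi')^d .
\]

Put $\vartheta=\log^+|\Phi|+\tau^++(\varphi'-P)/(P+4)$, a psh function on $\cN$
with values in $[0,3]$. Apply Lemma~\ref{lem:MA}(b) and expand. Since
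$dd^c\tau^+$ can occur at most $k$ times,
\[
(dd^c\varphi')^d\le d\,(P+4)^{k+1}(dd^c\vartheta)^d .
\]
By Lemmas~\ref{lem:cover} and~\ref{lem:MA}(a),
$\int_K(dd^c\vartheta)^d\le C^N30^d$. As $d$ and $k$ are at most $CN$, there are at
most $C^Np^{k+1}$ wells.
\end{proof}

\subsection{Choice of scale}

The constant $C_\sigma$ deteriorates as the curves approach $Y$. A pigeonhole
argument removes this difficulty. Fix $\gamma,\sigma_0\in(0,1)$, and put
\[
q(R)=\big\lceil\big(2(n+1)(1+\gamma)+\gamma\big)R^2\big\rceil .
\]
For a set $S$ of tests located in cores, let $M_S^0\subset M_S$ be the set of
curves for which every cell containing a test is $\sigma_0$-good.

\begin{lem}\label{lem:scale}
For every $A>1$ there is an integer $R_0$ such that, for every multiple $R$ of
$R_0$ and every set $S$ of $q(R)$ tests located in the cores of $[0,R]^2$,
\[
\vol x_S(M_S^0)\le A^{-R^2}.
\]
\end{lem}

\begin{proof}
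Fix an integer $J\ge m^2/\gamma$. Starting from $\sigma_0$, define $p_i$, $R_i'$ and
$\sigma_{i+1}$ for $0\le i<J$ as follows. Take $p_i$ with
$p_i^\gamma\ge2JAC_{\sigma_i}$. Take an integer $R_i'\ge30$ with
$(R_i'^2+1)\,C_{\sigma_i,p_i}^{R_i'}\le2^{R_i'^2}$. Take
$\sigma_{i+1}\in(0,\sigma_i]$ such that, for each $f\in M$, a square block of side
$R_i'$ containing a $\sigma_0$-good cell has only $\sigma_{i+1}$-good cells. This
is possible by compactness, since a curve that maps one core into $Y$ lies in $Y$.
Let $R_0$ be the product of the $R_i'$.

Let $f\in M_S^0$. For some $i$, at most $R^2/J$ cells of $[0,R]^2$ are
$\sigma_{i+1}$-good and $\sigma_i$-bad. Cut $[0,R]^2$ into blocks of side $R_i'$,
and keep those containing a test. All their cells are $\sigma_{i+1}$-good. So
together they have at most $\gamma R^2/m^2$ cells that are $\sigma_i$-bad.

Now fix $i$ and the number of $\sigma_i$-bad cells in each retained block, which
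leaves at most $R_i'^2+1$ choices per block. The corresponding part of
$x_S(M_S^0)$ lies in a product of sets, one for each block, to which
Proposition~\ref{prop:volume} applies by translation invariance. Summing over all
choices,
\[
\vol x_S(M_S^0)\le\sum_{i<J}(2C_{\sigma_i})^{R^2}\,
p_i^{\,2(n+1)(1+\gamma)R^2-q(R)}\le J(JA)^{-R^2}\le A^{-R^2}.\qedhere
\]
\end{proof}

\subsection{Mean dimension}

We can now prove \eqref{eq:goal}. We pass from volume to dimension with randomly
placed walls, adapting arguments of Lindenstrauss and Weiss~\cite{LW00}. Fix
$\e>0$ and $\gamma\in(0,1)$.

We first treat the curves close to $Y$. For a large integer $R_*$ there is a
continuous map $\pi$ from $M_Y$ to a polyhedron $\Pi$, with fibres of
$d_{R_*}$-diameter at most $\e$, such that
\[
\dim\Pi+1\le\big(\mdim(M_Y:\C)+\gamma\big)R_*^2 .
\]
Polyhedra are absolute neighbourhood retracts. So for small $\sigma_0$, the map
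$\pi$ extends to $\{\gap\le4\sigma_0\}$, with fibres of diameter at most $2\e$. Using
$\max(4\sigma_0-\gap,0)$ as the radial coordinate, we obtain a continuous map
$\tilde\pi$ from all of $M$ to the cone over $\Pi$. If
$\tilde\pi(f)=\tilde\pi(f')$, then either $d_{R_*}(f,f')\le2\e$ or both curves have
gap at least $4\sigma_0$. When $M_Y$ is empty, we take $\tilde\pi$ constant and
$4\sigma_0\le\min_M\gap$.

The other curves are separated by tests. There are $\e'>0$ and a finite subset
$E$ of the core of $[0,1]^2$ with this property: if $f,f'\in M$,
$\gap(f)\ge4\sigma_0$, and
\begin{equation}\label{eq:sep}
d_X(f(z),f'(z))\le\e'\quad
\text{for all $z\in E$ with $d_X(f(z),Y)\ge2\sigma_0$,}
\end{equation}
then $d_{R_*}(f,f')\le2\e$. Otherwise, taking $\e'\to0$ and $E$ denser and denser,
we would obtain in the limit two distinct curves agreeing on an open set.

Choose $t>0$ so that the sets $\{|\ell_x|^2\le3t\}$ have diameter at most
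$\min(\e',\sigma_0,s)$. Cover the compact set $\{d_X(\cdot,Y)\ge2\sigma_0\}$ by
finitely many sets $\{|\ell_c|^2<t\}$ with centres $c$ in it. Consider all tests
$(z,c)$ with $c$ one of these centres and $z\in(E+\Z[i])\cap[0,R]^2$. There are at
most $A_0R^2$ of them, with $A_0$ independent of $R$.

For each test $j$, draw $t_j$ uniformly and independently in $[t,2t]$. This
defines a compact \emph{wall} $\{f\in M:x_j(f)=t_j\}$, on which the cell of $j$ is
$\sigma_0$-good. If the walls indexed by $S$ have a common point, then
$(t_j)_{j\in S}\in x_S(M_S^0)$. By Lemma~\ref{lem:scale}, the probability that some
$q(R)$ walls have a common point is at most
\[
2^{A_0R^2}\,t^{-q(R)}\,A^{-R^2}.
\]
For large $A$, this is less than $1$ for every multiple $R$ of $R_0$. Fix a
multiple $R$ of $R_0R_*$, and levels $t_j$ such that no $q(R)$ walls meet. By
compactness the same holds for the thickened walls $\{t_j\le x_j\le t_j+t'\}$, for
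some $t'\in(0,t)$.

Let $\chi_j:M\to[0,1]$ be equal to $1$ where $x_j\le t_j$, equal to $0$ where $x_j$
is undefined or at least $t_j+t'$, and affine in $x_j$ in between. The continuous
map $(\chi_j)_j$ sends $M$ into the $(q(R)-1)$-skeleton of a cube. Two curves with
the same image satisfy \eqref{eq:sep} in every cell of $[0,R]^2$.

Cut $[0,R]^2$ into blocks of side $R_*$, and take the product of $(\chi_j)_j$ with
the translates of $\tilde\pi$ to these blocks. The fibres of this map have
$d_R$-diameter at most $2\e$. Therefore
\[
\dim_{2\e}(M,d_R)\le\big(\mdim(M_Y:\C)+\gamma\big)R^2+q(R).
\]
Divide by $R^2$ and let $R\to\infty$, then let $\gamma\to0$ and $\e\to0$. This gives
\eqref{eq:goal}, and proves Theorem~\ref{thm:main}.

\subsection{Remarks}

For completeness, we recall why a rational curve gives $\beta(X)>0$. The
deformations of an elliptic function provide a compact invariant family of
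nonconstant meromorphic functions with positive mean
dimension~\cite{Gro99,Tsu09,dC13}. After rescaling the source, composition with the
normalization of the curve embeds this family equivariantly in $\B_1(X)$.

The K\"ahler condition enters through the potentials $\phi_x$, which make
$v(\lambda)$ pluriharmonic. This is why controlling the area costs a single complex
parameter per node. The threefold of \cite[Proposition 6.2]{Tsu09} shows that none
of the three theorems extends to all compact Hermitian manifolds.

K3 surfaces illustrate the non-projective case. They all contain nonconstant Brody
curves, since Kummer surfaces are dense among them and hyperbolicity is
open~\cite{Bro78}. A very general one contains no compact curve, so it has
$\beta=0$, although $\beta>0$ on every Kummer surface. More generally, let
$(X_t,\omega_t)$ be a smooth family of compact K\"ahler manifolds in which $X_0$ has
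no rational curve. Then $a(X_t)\to\infty$ by Gromov's compactness theorem, and
Theorem~\ref{thm:sharp} gives $\beta(X_t)\to0$.

We leave two questions open. Does equality in Theorem~\ref{thm:sharp}, with
$\beta(X)>0$, characterize $\P^n$? Is the limit in Theorem~\ref{thm:local} always
attained for some finite $b$?

\begin{thebibliography}{LSWZ26}

\bibitem[Bar16]{Bar16}
D.~Barlet, Note on rational $1$-dimensional compact cycles, arXiv:1606.08987.

\bibitem[BT82]{BT82}
E.~Bedford and B.~A. Taylor, A new capacity for plurisubharmonic functions,
\emph{Acta Math.} 149 (1982), 1--40.

\bibitem[Bom70]{Bom70}
E.~Bombieri, Algebraic values of meromorphic maps,
\emph{Invent. Math.} 10 (1970), 267--287.

\bibitem[Bro78]{Bro78}
R.~Brody, Compact manifolds and hyperbolicity,
\emph{Trans. Amer. Math. Soc.} 235 (1978), 213--219.

\bibitem[dC13]{dC13}
B.~Freitas Paulo da Costa, Deux exemples sur la dimension moyenne d'un espace de
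courbes de Brody, \emph{Ann. Inst. Fourier} 63 (2013), 2223--2237.

\bibitem[Dem]{Dem}
J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book,
2012.

\bibitem[Fuj78]{Fuj78}
A.~Fujiki, Closedness of the Douady spaces of compact K\"ahler spaces,
\emph{Publ. Res. Inst. Math. Sci.} 14 (1978), 1--52.

\bibitem[Gro99]{Gro99}
M.~Gromov, Topological invariants of dynamical systems and spaces of holomorphic
maps~I, \emph{Math. Phys. Anal. Geom.} 2 (1999), 323--415.

\bibitem[IS00]{IS00}
S.~Ivashkovich and V.~Shevchishin, Gromov compactness theorem for $J$-complex
curves with boundary, \emph{Int. Math. Res. Not.} 2000, no.~22, 1167--1206.

\bibitem[JLR25]{JLR25}
E.~Jovinelly, B.~Lehmann and E.~Riedl, Optimal bounds in Bend-and-Break,
arXiv:2509.08065.

\bibitem[LSWZ26]{LSWZ26}
Y.~Li, H.~Sun, Z.~Wang and X.~Zhou, Disc functionals and rational curves,
arXiv:2611.30833.

\bibitem[LW00]{LW00}
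E.~Lindenstrauss and B.~Weiss, Mean topological dimension,
\emph{Israel J. Math.} 115 (2000), 1--24.

\bibitem[MT15]{MT15}
S.~Matsuo and M.~Tsukamoto, Brody curves and mean dimension,
\emph{J. Amer. Math. Soc.} 28 (2015), 159--182.

\bibitem[MM86]{MM86}
Y.~Miyaoka and S.~Mori, A numerical criterion for uniruledness,
\emph{Ann. of Math.} 124 (1986), 65--69.

\bibitem[Ou25]{Ou25}
W.~Ou, A characterization of uniruled compact K\"ahler manifolds,
arXiv:2501.18088.

\bibitem[Tsu08]{Tsu08}
M.~Tsukamoto, Moduli space of Brody curves, energy and mean dimension,
\emph{Nagoya Math. J.} 192 (2008), 27--58.

\bibitem[Tsu09]{Tsu09}
M.~Tsukamoto, Deformation of Brody curves and mean dimension,
\emph{Ergodic Theory Dynam. Systems} 29 (2009), 1641--1657.

\bibitem[Tsu18]{Tsu18}
M.~Tsukamoto, Mean dimension of the dynamical system of Brody curves,
\emph{Invent. Math.} 211 (2018), 935--968.

\end{thebibliography}

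\end{document}
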